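\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Vol}{\operatorname{Vol}}

\title{On minimal Legendrian spheres in $\mathbb{S}^7$ and the Legendrian spherical Bernstein problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
This paper is about embedded minimal Legendrian spheres. By a theorem of Yau, a minimal Legendrian $2$-sphere in $\Sp^5$ is an equator. We prove that this rigidity fails in the next dimension: $\Sp^7$ contains embedded minimal Legendrian $3$-spheres of arbitrarily large volume. Their cones are special Lagrangian, have an isolated singularity, and are homeomorphic to $\R^4$. The spheres are invariant under a circle whose orbit space is a $2$-sphere. We weaken the Legendre condition to a divergence equation for the Reeb component of the derivative, and solve the resulting elliptic problem by the implicit function theorem. The Reeb component is then a harmonic one form on the $2$-sphere, so it vanishes.
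\end{abstract}

\section{Introduction}
Let $L$ be a closed connected $n$-manifold and $F$ an immersion of $L$ into the unit sphere $\Sp^{2n+1}\subset\C^{n+1}$. On the sphere we consider the forms
\begin{equation}
\alpha=\langle iz,\cdot\rangle,\qquad \Omega(z,\cdot,\dots,\cdot),
\end{equation}
where $z$ is the position vector, $\langle\cdot,\cdot\rangle$ is the real inner product and $\Omega=dz_1\wedge\dots\wedge dz_{n+1}$. The form $\alpha$ is a contact form with Reeb field $\mathbf R=iz$.

\begin{defi}
The immersion $F$ is \textbf{Legendrian} if $F^*\alpha=0$. It is \textbf{special Legendrian} if
\begin{equation}\label{SL}
F^*\alpha=0,\qquad F^*\im\Omega(z,\cdot,\dots,\cdot)=0.
\end{equation}
\end{defi}

A Legendrian immersion is minimal if and only if it becomes special Legendrian after multiplication by a constant of modulus one. The cone over a special Legendrian submanifold is special Lagrangian, and hence volume minimizing (\cite{HL}). If the submanifold is embedded and is not an equator, the cone has an isolated singularity. One would like to know whether such a singularity can always be seen in the topology of its link.

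\medskip
\textbf{The Legendrian spherical Bernstein problem.} Is every embedded minimal Legendrian $n$-sphere in $\Sp^{2n+1}$ an equator?
\medskip

The answer is yes for $n=2$, even for immersions (Yau \cite{Yau}; see also Haskins \cite{Ha}). We show that it is no for $n=3$. Thus three is the first dimension in which rigidity fails.

\begin{thm}[Theorem \ref{main}]
Let $q$ be a sufficiently large odd integer and $p=3q+1$. There is a real analytic embedded special Legendrian submanifold $L_q\subset\Sp^7$ which is diffeomorphic to $\Sp^3$ and invariant under the circle $\diag(e^{ip\theta},e^{-ip\theta},e^{iq\theta},e^{-iq\theta})$. Moreover $\Vol(L_q)/q\to6\sqrt3\,\pi^2$ as $q\to\infty$.
\end{thm}

\begin{cor}
There are infinitely many noncongruent special Lagrangian cones in $\C^4$ which are singular exactly at the origin and are homeomorphic to $\R^4$.
\end{cor}

The corollary contrasts with Mumford's theorem \cite{Mu} that a point of a normal complex surface with simply connected link is smooth. For minimal hypersurfaces the spherical Bernstein problem is due to Chern, and the first counterexamples are due to Hsiang \cite{Hs}.

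In the Legendrian setting the closest earlier result is that of Bhattacharya, Orriols and Skorobogatova \cite{BOS}. From an $SO(3)$-invariant ordinary differential equation they recently obtained a singular special Lagrangian cone which is a graph over $\R^5$. This answers the problem for $n=4$. No such graph exists over $\R^4$, by Nadirashvili and Vl\u{a}du\c{t} \cite{NV}. For $n=3$, a nontrivial \emph{immersed} sphere was found by Chen, Dillen, Verstraelen and Vrancken \cite{CDVV}. Its image in $\Sp^7$ is the $SU(2)$-orbit of the binary cubic $x^3+y^3$, which is the lens space $\Sp^3/\mathbb Z_3$. Many other special Legendrian submanifolds are known (cf.~\cite{Jo}, \cite{HK1}, \cite{HK2}, \cite{HOP}), but to our knowledge the equators were the only simply connected embedded ones in $\Sp^7$.

Our starting point is an argument of Luo \cite{Luo}. He observed that on a Legendrian surface in $\Sp^5$ the Reeb component of the Willmore operator is a divergence. The mean curvature form of a Willmore Legendrian surface is therefore coclosed. It is closed in any case, so on a $2$-sphere it vanishes. In other words, on a $2$-sphere one divergence equation in the Reeb direction is enough to kill a whole one form. Luo uses this to prove rigidity. We use it to prove existence. Our $2$-sphere is the orbit space of a circle action on $\Sp^3$, and our one form is the Reeb component $\lambda=F^*\alpha$ of the derivative. We replace the equation $\lambda=0$ by $d{*\lambda}=0$, which turns (\ref{SL}) into a Fredholm problem, and we show in Theorem \ref{harmonic} that nothing is lost. The same argument computes the kernel of the linearized problem.

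\begin{rem}
Several other ideas are borrowed. Special Legendrian surfaces are treated as pseudoholomorphic curves in \cite{BR}. Coupling a Cauchy--Riemann equation on a contact distribution with $d{*\lambda}=0$ comes from contact topology (\cite{Ho}, \cite{OW}). There the complex structure is compatible with $d\alpha$, whereas our complex lines are Lagrangian, and this is why $\lambda$ is closed. Our solutions are close to a holomorphic sphere with two flow lines attached, a type of configuration familiar from adiabatic limits in Floer theory (cf.~\cite{OZ}). The reciprocal of the order of a symmetry is also the small parameter in \cite{HOP}.
\end{rem}

\textbf{Plan of the paper:} Section 2 describes the circle action and two model solutions. In section 3 we reduce (\ref{SL}) to the orbit space and relax the Legendre condition. In section 4 we solve the reduced equation. The appendix shows that the solutions close up to embedded spheres.

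\section{Basic material}
From now on $n=3$. We write $J$ for multiplication by $i$ and $\omega=\langle J\cdot,\cdot\rangle$, so that $d\alpha=2\omega$.

\subsection{Special Legendrian submanifolds}
We need two standard facts. The first holds because a calibrated $C^1$ submanifold is stationary (\cite{HL}) and a stationary $C^1$ submanifold is analytic (\cite{Mo}).

\begin{lem}\label{regular}
A $C^1$ submanifold of $\Sp^7$ of dimension three which satisfies (\ref{SL}) is real analytic.
\end{lem}

\begin{lem}\label{jacobi}
Let $V$ be a vector field along a special Legendrian immersion in $\Sp^7$ which preserves (\ref{SL}) to first order, and let $h=\alpha(V)$. Then
\[
V^\perp=h\mathbf R+\tfrac12J\nabla h,\qquad \Delta h+8h=0.
\]
\end{lem}
\begin{proof}
The variation of $F^*\alpha$ is $dh+2\omega(V,\cdot)$, which gives the first formula. The normal variation of the cone is then $J\nabla(r^2h/2)$. It preserves the phase to first order exactly when $r^2h$ is harmonic on the cone (\cite{McL}), and this is the second formula.
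\end{proof}

\subsection{Circle actions}
Put
\[
\xi_1=\diag(i,-i,0,0),\quad \xi_2=\diag(0,0,i,-i),\quad g_\varphi=\exp(\varphi_1\xi_1+\varphi_2\xi_2).
\]
The torus $\T=\{g_\varphi\}\subset SU(4)$ acts freely at all points with $(z_1,z_2)\ne0$ and $(z_3,z_4)\neq0$. For $a\in[3,4]$ let $A=a\xi_1+\xi_2$ and
\[
M_a=\{z\in\Sp^7:\alpha(Az)=0\}=\{z\in\Sp^7: a|z_1|^2+|z_3|^2=a|z_2|^2+|z_4|^2\}.
\]
This is a compact hypersurface with normal $JAz$. On $M_a$ the nonzero vectors $z$ and $Az$ are Hermitian orthogonal. Let $D_z$ be the orthogonal complement of their complex span, and write $V^D$ for the orthogonal projection of $V$ to $D_z$. Then
\[
T_zM_a=D_z\oplus\R\mathbf R\oplus\R Az.
\]
We define a complex $2$-form $\sigma$ and a real endomorphism $I$ of $D$ by
\[
\sigma(V,W)=|Az|^{-1}\Omega(Az,z,V,W),\qquad \langle IV,W\rangle=\re\sigma(V,W).
\]
For $V,W\in T_zM_a$ we have
\begin{equation}\label{horizontal}
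\omega(V,W)=\omega(V^D,W^D),\qquad \Omega(Az,z,V,W)=|Az|\,\sigma(V^D,W^D).
\end{equation}

\begin{lem}\label{structure}
(1) $I$ is an isometry with $I^2=-1$ and $IJ=-JI$. A real $2$-plane in $D_z$ is $I$-invariant if and only if $\omega$ and $\im\sigma$ vanish on it.

(2) The diagonal matrices in $SU(4)$ preserve $M_a$, $D$ and $I$. The conjugation $c(z)=\bar z$ preserves $M_a$ and $D$, reverses $\alpha$, and anticommutes with $I$ and $J$.

(3) $D$ has a unit section $e$, smooth in $(a,z)$, with $e(\bar z)=\overline{e(z)}$.
\end{lem}
\begin{proof}
(1) Any unit vector $e_1\in D_z$ extends to a unitary basis with $\sigma(e_1,e_2)=1$. The map $I$ is conjugate linear, with $Ie_1=e_2$ and $Ie_2=-e_1$. The conditions $\omega(e_1,W)=\im\sigma(e_1,W)=0$ say that $W$ is a real combination of $e_1$ and $e_2$.

(2) Diagonal matrices commute with $A$, and $cA=-Ac$.

(3) On $M_a$ neither $(z_1,z_3)$ nor $(z_2,z_4)$ vanishes. Hence the vector $(-\bar z_3,0,\bar z_1,0)$, which is Hermitian orthogonal to $z$, is not a complex multiple of $Az$. We normalize its projection to $D_z$.
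\end{proof}

The frame $(e,Je,Ie,IJe,\mathbf R)$ gives isometries
\[
E(z):\R^4\oplus\R\to D_z\oplus\R\mathbf R .
\]
In this frame $I$, $J$ and $c$ are constant matrices, and $c=\diag(1,-1,-1,1,-1)$.

We also need the vector field
\begin{equation}
Z(z)=-I(\xi_1z)^D
\end{equation}
on $M_a$. Its flow $\Phi_\tau$ commutes with $c$ and with the diagonal matrices in $SU(4)$, in particular with $\varepsilon=\diag(-1,1,1,-1)$.

\medskip
\textbf{The equator.} Write points of $\Sp^3\subset\C^2$ as $(\sin\vartheta\, e^{i\varphi_1},\cos\vartheta\, e^{i\varphi_2})$, where $0\le\vartheta\le\pi/2$. Put
\[
\ell(\vartheta)=\tfrac1{\sqrt2}(\sin\vartheta,\sin\vartheta,\cos\vartheta,\cos\vartheta),\qquad \iota(\vartheta,\varphi)=g_\varphi\ell(\vartheta).
\]
Then $\iota$ is an isometric embedding onto the special Legendrian equator $\{z_2=\bar z_1,\ z_4=\bar z_3\}\subset M_a$. For $0<\vartheta<\pi/2$, Lemma \ref{structure} shows that the orthogonal vectors $\ell'$ and $(\xi_1\ell)^D$ span an $I$-invariant plane. Since $\Omega(\xi_2\ell,\ell,\xi_1\ell,\ell')=-\sin\vartheta\cos\vartheta$, we get
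\[
Z(\ell)=\frac{\sin\vartheta\cos\vartheta}{\sqrt{a^2\sin^2\vartheta+\cos^2\vartheta}}\;\ell'.
\]
Thus $\Phi_\tau(\ell(\pi/4))=\ell(\Theta(\tau))$ for an increasing diffeomorphism $\Theta:\R\to(0,\pi/2)$ with $\Theta(0)=\pi/4$. From $\frac14\le(\log\tan\Theta)'\le1$ we obtain
\begin{equation}\label{theta}
\sin\Theta\cos\Theta\ge\tfrac12e^{-|\tau|},\qquad \Theta'\ge\tfrac18e^{-|\tau|}.
\end{equation}

\textbf{The Calabi torus.} Let $a=3$ and
\[
\Sigma=\{(y,x)\in\C\times\R:2|y|^2+x^2=\tfrac34\},\qquad X(y,x)=(y,\tfrac12,x,\bar y)\in M_3 .
\]
With $\tilde y=e^{2i\theta}y$ we have
\begin{equation}\label{calabi}
e^{\theta A}X(y,x)=\big(e^{i\theta}\tilde y,\ \tfrac12e^{-3i\theta},\ e^{i\theta}x,\ e^{i\theta}\bar{\tilde y}\big).
\end{equation}
This is a Legendrian immersion of $\Sigma\times\R$ with induced metric
\begin{equation}\label{metric}
2|d\tilde y|^2+dx^2+3d\theta^2,
\end{equation}
the product of a line and a round sphere of radius $\sqrt3/2$. It is special Legendrian. Indeed, where $\theta=0$ and $y$ is real, the tangent space of the cone is spanned by two real and two imaginary vectors. The other points are reached by the symmetries $e^{\theta A}$ and $\diag(e^{i\phi},1,1,e^{-i\phi})$.

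By Lemma \ref{structure}, there is a complex structure on $\Sigma$ for which the injective map $Y\mapsto dX(Y)^D$ is complex linear into $(D,I)$. The involution $(y,x)\mapsto(\bar y,x)$ is antiholomorphic. We identify $\Sigma$ with the Riemann sphere by the holomorphic coordinate $w$ which takes the values $0,\infty,1$ at $(\frac12,\frac12)$, $(-\frac12,\frac12)$ and the north pole $(0,\frac{\sqrt3}2)$. The involution becomes $w\mapsto\bar w$, and
\[
X(0)=\ell(\pi/4),\qquad X(\infty)=\varepsilon\ell(\pi/4).
\]
The points $0$ and $\infty$ separate the two poles on the fixed circle. So the south pole lies on the negative real axis.

For general $a$ we let $X_a:\Sigma\to M_a$ be the normalization of
\[
\Big(y,\ \sqrt{((a-1)|y|^2+x^2)/a},\ x,\ \bar y\Big).
\]
Then $X_3=X$ and $X_a(\bar w)=\overline{X_a(w)}$, and $X_a$ agrees with $X$ at $0$ and $\infty$.

The following two $\T$-invariant maps will be used to separate orbits:
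\[
P(z)=(z_1z_2,\,z_3z_4)\in\C^2,\qquad Q(z)=(|z_1|^2-|z_2|^2,\,\im z_1z_2)\in\R^2 .
\]

\begin{lem}\label{invariants}
(1) $\T$ acts freely at every point of $X(\Sigma)$. The map $P\circ X$ is an immersion, and its only multiple point is a transverse double point formed by the two poles.

(2) $Q$ vanishes on the images of $\iota$ and $\varepsilon\iota$, and $Q\circ X$ is a local diffeomorphism at $0$ and $\infty$. At these two points $Z\notin dX(T\Sigma)^D$.
\end{lem}
\begin{proof}
We have $z_2\neq0$ and $(z_3,z_4)\ne0$ on $X(\Sigma)$, and $P\circ X=(y/2,\,x\bar y)$. The tangent planes at the poles are $\{(y/2,\pm\frac{\sqrt3}2\bar y)\}$. This gives (1). The first sentence of (2) follows from the definition of $\iota$ and from $Q\circ X=(|y|^2-\frac14,\frac12\im y)$. Since $dX(Y)^D-dX(Y)$ is a multiple of $AX$, the map $dQ$ is injective on $dX(T\Sigma)^D$ at $0$ and $\infty$. But there it kills the nonzero vector $Z$.
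\end{proof}

\section{Invariant Legendrian spheres and the relaxed problem}
\subsection{Definitions and the reduced equation}
We write $w=e^{s+it}$ and regard $\Sigma\setminus\{0,\infty\}$ as the cylinder $\R\times\R/2\pi\mathbb Z$. Let $\beta\in[0,1]$ and $a=3+\beta$. For a map $u$ from the cylinder to $M_a$ we put
\[
\nabla_tu=u_t+\beta\xi_1u,\qquad \lambda(u)=\alpha(u_s)\,ds+\alpha(\nabla_tu)\,dt .
\]
The \textbf{reduced equation} is
\begin{equation}\label{reduced}
u_s^D+I(\nabla_tu)^D=0,\qquad \lambda(u)=0.
\end{equation}
For $\beta=0$ it is solved by $X$. For every $\beta$ and every constant $\tau$ it is solved by $\ell(\Theta(\beta s+\tau))$ and by $\varepsilon\ell(\Theta(\beta s+\tau))$.

\begin{pro}\label{lift}
Let $q$ be a positive integer, $p=3q+1$ and $\beta=1/q$. If $u$ is a smooth solution of (\ref{reduced}), then
\begin{equation}\label{F}
F(s,\varphi_1,\varphi_2)=g_\varphi\,u(s,\,q\varphi_1-p\varphi_2)
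\end{equation}
satisfies (\ref{SL}). Its volume element is $q|Au|\,|u_s^D|^2\,ds\,d\varphi_1d\varphi_2$.
\end{pro}
\begin{proof}
Since $a=p/q$, we have
\begin{equation}\label{dF}
F_s=g_\varphi u_s,\qquad F_{\varphi_1}=q\,g_\varphi\nabla_tu,\qquad aF_{\varphi_1}+F_{\varphi_2}=g_\varphi Au .
\end{equation}
The form $\alpha$ vanishes on these three vectors, and $(\nabla_tu)^D=Iu_s^D$. Now apply (\ref{horizontal}) and Lemma \ref{structure}.
\end{proof}

The system (\ref{reduced}) has six equations. It has only five essential unknowns, because $u$ can be replaced by $e^{fA}u$ for any real function $f$. We therefore weaken its second equation. We also introduce a constant $\kappa$, which will remove a cokernel. Fix a smooth function $\chi(s)\not\equiv0$ with $0\le\chi\le1$ and support in $[-1,1]$, and put
\[
I_\kappa=\cos(\kappa\chi)I+\sin(\kappa\chi)J,\qquad \eta(u,\kappa)=u_s^D+I_\kappa(\nabla_tu)^D .
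\]
Note that $I_\kappa^2=-1$.

\begin{defi}
A pair $(u,\kappa)$, with $u\in W^{1,4}_{loc}$ on the cylinder and $|\kappa|<1$, is a \textbf{relaxed solution} if $\lambda(u)\in L^4(\Sigma)$ and
\begin{equation}
\eta(u,\kappa)=0,\qquad d{*\lambda(u)}=0\quad\text{weakly on }\Sigma .
\end{equation}
\end{defi}

\subsection{The Reeb component}
\begin{thm}\label{harmonic}
If $(u,\kappa)$ is a relaxed solution and $\chi u_s^D\not\equiv0$, then $\kappa=0$ and $u$ solves (\ref{reduced}).
\end{thm}
\begin{proof}
Locally $\lambda(u)$ is the pullback of $\alpha$ by $e^{\beta t\xi_1}u$. We have $(\nabla_tu)^D=I_\kappa(u_s^D-\eta)$, so (\ref{horizontal}) gives
\begin{equation}\label{dlambda}
d\lambda(u)=2\Big(\sin(\kappa\chi)|u_s^D|^2-\omega(u_s^D,I_\kappa\eta)\Big)\,ds\wedge dt
\end{equation}
for every pair $(u,\kappa)$, in the sense of distributions on the cylinder.

Now let $\eta=0$. The right hand side vanishes near $0$ and $\infty$. These points can be cut out by functions whose differentials tend to zero in $L^{4/3}(\Sigma)$, and $\lambda\in L^4(\Sigma)$. Hence (\ref{dlambda}) holds on all of $\Sigma$. Testing with a constant we find
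\[
\int\sin(\kappa\chi)|u_s^D|^2\,ds\,dt=0,
\]
so $\kappa=0$. Then $\lambda$ is both closed and coclosed. By Weyl's lemma it is a smooth harmonic one form on the $2$-sphere $\Sigma$, and therefore $\lambda=0$.
\end{proof}

\subsection{Minimal Legendrian spheres in $\Sp^7$}
\begin{thm}\label{main}
For every sufficiently large odd $q$, with $p=3q+1$, there is a real analytic embedded special Legendrian $3$-sphere $L_q\subset\Sp^7$ which is invariant under $\exp(\theta(p\xi_1+q\xi_2))$, $\theta\in\R$. Moreover $\Vol(L_q)/q\to6\sqrt3\,\pi^2$.
\end{thm}

The sphere $L_q$ is the closure of the image of (\ref{F}), for the solution $u$ of the next section. The proof is completed in the appendix. Our method leaves two questions open.

\medskip
\textbf{Problem 1.} What is the least volume of an embedded minimal Legendrian $3$-sphere in $\Sp^7$ other than an equator?

\textbf{Problem 2.} Does the Legendrian spherical Bernstein problem have a negative answer for every $n\ge3$?

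\section{The existence theorem}
In this section $\beta\ge0$ is small, $a=3+\beta$, and $C$ denotes constants independent of $\beta$. Pointwise norms refer to the metric $ds^2+dt^2$, and we put $\rho=e^{-|s|}$. A map $u$ is called \emph{symmetric} if $u(\bar w)=c\,u(w)$. A function or one form is called \emph{odd} if it changes sign under pullback by $w\mapsto\bar w$. We regard $\eta$ as $\R^4$-valued by means of the frame $E(u)$. By Lemma \ref{structure}, if $u$ is symmetric then $\eta(u,\kappa)$ is symmetric and $\lambda(u)$ is odd.

Fix a smooth function $\psi$ with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$. For $\nu=(\tau_-,\tau_+,\kappa)\in\R^3$ with $|\nu|\le\frac12$ we define a symmetric map $v$ by
\begin{equation}\label{v}
v=\Phi_{\beta s+\tau(s)}\big(X_a(w)\big),\qquad \tau(s)=\tau_-\psi(-s)+\tau_+\psi(s).
\end{equation}
On the ends we compare $v$ with the exact solutions
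\[
\gamma(s)=\ell(\Theta(\beta s+\tau_-))\quad(s\le-2),\qquad \gamma(s)=\varepsilon\ell(\Theta(\beta s+\tau_+))\quad(s\ge2).
\]

\begin{thm}\label{existence}
For every sufficiently small $\beta>0$ there are $\tau_\pm$ with $|\tau_\pm|\le C\beta$ and a smooth symmetric solution $u$ of (\ref{reduced}) such that
\begin{equation}\label{close}
|u-v|+|d(u-v)|\le C\beta\rho^{1/2}.
\end{equation}
\end{thm}

We first estimate the error $\mathcal N_\beta(\nu)=(\eta(v,\kappa),\lambda(v))$.

\begin{lem}\label{error}
(1) On $|s|\ge2$, the map $v-\gamma$ and its derivatives of order at most three in $(s,t,\nu)$ are bounded by $C\rho^{9/10}$.

(2) $\mathcal N_\beta(\nu)$ and its derivatives of order at most two in $(s,t,\nu)$ are bounded by $C\rho^{9/10}$.

(3) $\mathcal N_\beta(0)$ and its first derivatives in $(s,t)$ are bounded by $C\beta\rho^{9/10}$.
\end{lem}
\begin{proof}
By compactness and Gronwall's inequality, the derivatives of order at most five of $(a,\tau,z)\mapsto\Phi_\tau(z)$ are bounded by $Ce^{C|\tau|}$. As $X_a$ is smooth on $\Sigma$, the difference $X_a-X(0)$ and its derivatives in $(a,s,t)$ are $O(\rho)$ for $s\le0$. The same holds for $X_a-X(\infty)$ and $s\geq0$. This proves (1) with the bound $Ce^{C\beta|s|}\rho$. Part (2) follows because $\gamma$ solves (\ref{reduced}) and $I_\kappa=I$ on $|s|\ge2$.

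For $\nu=0$ we have $v_s=\beta Z(v)+d\Phi_{\beta s}(\partial_sX_a)$. The term $\beta Z(v)$ cancels $\beta I(\xi_1v)^D$, so
\begin{align*}
\eta&=\big(d\Phi_{\beta s}\partial_sX_a\big)^D+I\big(d\Phi_{\beta s}\partial_tX_a\big)^D,\\
\lambda&=\alpha(d\Phi_{\beta s}\,dX_a)+\beta\,\alpha(\xi_1v)\,dt .
\end{align*}
The last term obeys (3) by (1), since $\alpha(\xi_1\gamma)=0$. The other terms give zero at $\beta=0$. Their derivatives in $\beta$ are $O((1+|s|)e^{C\beta|s|}\rho)$, also after one differentiation in $(s,t)$. This proves (3).
\end{proof}

For functions and one forms on the cylinder put
\[
\|f\|^4=\int|f|^4\rho^{-2}\,ds\,dt .
\]
On one forms this norm is equivalent to that of $L^4(\Sigma)$. Let $\widehat{\mathcal E}$ be the space of symmetric maps $\zeta=(\zeta',h)\in W^{1,4}(\Sigma,\R^4\oplus\R)$. The component $h$ of such a map is odd. Let $\mathcal E$ be the subspace on which $\zeta(0)=\zeta(\infty)=0$. By Hardy's inequality for the exponent $4>2$, the norm of $\mathcal E$ is equivalent to $\|\zeta\|+\|d\zeta\|$. It also controls $\sup|\zeta|$.

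Let $\mathcal G$ be the space of pairs consisting of a symmetric $\R^4$-valued function $f$ with $\|f\|<\infty$ and an odd exact one form in $L^4(\Sigma)$. Let $\Pi$ be the Hodge projection onto exact one forms on $\Sigma$. It is bounded on $L^4$, it preserves oddness, and its kernel consists of the weakly coclosed forms. On a small fixed ball in $\mathcal E\oplus\R^3$ we define
\begin{equation}
\mathcal F_\beta(\zeta,\nu)=\big(\eta(u,\kappa),\,\Pi\lambda(u)\big),\qquad u=\exp_v\big(E(v)\zeta\big),
\end{equation}
where $\exp$ is the exponential map of $M_a$.

\begin{lem}\label{uniform}
$\mathcal F_\beta$ is a $C^2$ map into $\mathcal G$, with second derivative bounded independently of $\beta$. Moreover $\|\mathcal F_\beta(0)\|\le C\beta$, and $d\mathcal F_\beta(0)\to d\mathcal F_0(0)$ in operator norm as $\beta\to0$.
\end{lem}
\begin{proof}
By the chain rule and Taylor's formula in $\zeta$,
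\begin{equation}\label{expansion}
(\eta(u,\kappa),\lambda(u))=\mathcal A\,d\zeta+\mathcal B\,\zeta+\mathcal N_\beta(\nu),\qquad \mathcal B=\mathcal B_1\,dv+\beta\mathcal B_2,
\end{equation}
where $\mathcal A,\mathcal B_1,\mathcal B_2$ are smooth functions of $(a,v,\zeta,\kappa\chi)$. Since $I$ is constant in our frame, at $\zeta=0$ and $\kappa=0$ the coefficient $\mathcal A$ equals the constant $\mathcal A_0$ given by
\begin{equation}\label{principal}
\mathcal A_0\,d\zeta=(\partial_s\zeta'+I\partial_t\zeta',\ dh).
\end{equation}
By Lemma \ref{error}(1), $\mathcal A$, $\mathcal B$ and their derivatives of order at most three in $(\zeta,\nu)$ are uniformly bounded. Since $\|\rho^{9/10}\|<\infty$, the $C^2$ bound and the bound on $\mathcal F_\beta(0)$ follow from Lemma \ref{error}(2) and (3).

At $(\zeta,\nu)=0$ we have $|\mathcal B|\le C(\beta+\rho^{9/10})$, and $\mathcal B$ converges locally uniformly as $\beta\to0$. Hence it converges uniformly on the cylinder. Finally $\partial_\nu\mathcal N_\beta(0)$ converges in the norm $\|\cdot\|$, by Lemma \ref{error}(2) and dominated convergence.
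\end{proof}

\begin{lem}\label{onto}
The operator $d\mathcal F_0(0)$ has a bounded right inverse.
\end{lem}
\begin{proof}
Let $\beta=0$ and let $\mathcal L:\widehat{\mathcal E}\oplus\R\to\mathcal G$ be the linearization of $(u,\kappa)\mapsto(\eta,\Pi\lambda)$ at $(X,0)$. We identify $\zeta$ with the vector field $E(X)\zeta$. Then
\begin{equation}\label{restriction}
d\mathcal F_0(0)(\zeta,\nu)=\mathcal L\big(\zeta+\tau(s)Z(X),\,\kappa\big).
\end{equation}

\emph{The index of $\mathcal L$ is $3$.} We view $\eta$ as the $ds$-coefficient of a $(0,1)$-form on $\Sigma$ with values in $(\R^4,I)\cong\C^2$. For $\beta=0$ the equations are conformally invariant and $X$ is smooth on $\Sigma$. So $\mathcal L$ differs from (\ref{principal}) by a compact operator. On the Riemann sphere, $\bar\partial$ maps $W^{1,4}$ functions onto $L^4$ forms of type $(0,1)$, and its kernel consists of the constants. By averaging it is also onto between the symmetric subspaces, where its kernel has real dimension $2$. The map $h\mapsto dh$ is an isomorphism from odd functions to odd exact forms. With the variable $\kappa$, the index is $3$.

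\emph{The kernel of $\mathcal L$ has dimension $3$.} Let $\mathcal L(\zeta,\kappa)=0$ and let $\dot\lambda$ be the corresponding variation of $\lambda$. Linearizing (\ref{dlambda}) gives
\[
d\dot\lambda=2\kappa\chi|X_s^D|^2\,ds\wedge dt .
\]
As in Theorem \ref{harmonic}, we get $\kappa=0$, and then $\dot\lambda$ is harmonic and vanishes. Now $\bar\partial\zeta'$ and $dh$ are linear in $\zeta$ with smooth coefficients, so $\zeta$ is smooth. By (\ref{horizontal}), the field $e^{\theta A}\zeta$ along the Calabi torus (\ref{calabi}) preserves (\ref{SL}) to first order. Its Reeb component is $h(e^{-2i\theta}\tilde y,x)$. By Lemma \ref{jacobi} and (\ref{metric}),
\[
\tfrac43\big(\Delta_{\Sp^2}+\partial_\phi^2\big)h+8h=0,
\]
where $\Sigma$ is scaled linearly to the unit sphere and $\phi=\arg y$. A spherical harmonic of degree $l$ and order $m$ solves this equation only if $l(l+1)+m^2=6$. As $|m|\le l$, this forces $(l,m)=(2,0)$. But $h$ is odd in $\phi$, so $h=0$.

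By Lemma \ref{jacobi} again, $\zeta$ is tangent to the Calabi torus. Thus $\zeta=dX(Y)^D$ for a vector field $Y$ on $\Sigma$. Variations of the form $fAX$ do not affect the linearized equations, so $\zeta$ acts as the reparametrization $dX(Y)$. It lies in the kernel exactly when $Y$ is holomorphic. By symmetry the kernel therefore corresponds to
\[
Y=(c_0+c_1w+c_2w^2)\partial_w,\qquad c_0,c_1,c_2\in\R .
\]
It follows that $\mathcal L$ is onto.

\emph{The conditions at $0$ and $\infty$.} At each of these points, an element of $\widehat{\mathcal E}$ takes its value in the $2$-dimensional fixed space of $c$. By Lemma \ref{invariants}(2), this space is spanned by $Z$ and by $dX(Y)^D$ with $Y$ tangent to the real circle. Choosing $c_0$ and $c_2$, we can add an element of $\ker\mathcal L$ so that both values become multiples of $Z$. The result has the form $\zeta+\tau(s)Z(X)$ with $\zeta\in\mathcal E$. By (\ref{restriction}), $d\mathcal F_0(0)$ is onto. Its kernel is finite dimensional, so it has a bounded right inverse.
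\end{proof}

\textbf{Proof of Theorem \ref{existence}.} By Lemmas \ref{uniform} and \ref{onto}, $d\mathcal F_\beta(0)$ has a right inverse $K_\beta$ with $\|K_\beta\|\le C$ for small $\beta$. The map $f\mapsto f-\mathcal F_\beta(K_\beta f)$ is then a contraction of the closed ball of radius $2\|\mathcal F_\beta(0)\|$ in $\mathcal G$. Its fixed point gives a zero of $\mathcal F_\beta$ with
\[
\|\zeta\|+\|d\zeta\|+|\nu|\le C\beta .
\]
By (\ref{expansion}) we have $\lambda(u)\in L^4(\Sigma)$, so $(u,\kappa)$ is a relaxed solution. On $|s|\le1$ the map $u$ is $W^{1,4}$-close to $X$, so $\chi u_s^D\not\equiv0$. By Theorem \ref{harmonic}, $\kappa=0$ and $u$ solves (\ref{reduced}).

Thus the whole expression (\ref{expansion}) vanishes:
\[
\mathcal A_0\,d\zeta=(\mathcal A_0-\mathcal A)\,d\zeta-\mathcal B\zeta-\mathcal N_\beta(\nu).
\]
Apply $\partial_s-I\partial_t$ to the first component and the divergence to the second. The left hand side becomes $\Delta\zeta$, and we obtain a second order system in divergence form. On a unit disc centred at $(s,t)$, the $W^{1,4}$ and $C^{0,1/2}$ norms of $\zeta$ are at most $C\beta\rho^{1/2}$. Hence $\mathcal A_0-\mathcal A$ is small in $C^{0,1/2}$, and the system is strongly elliptic. By Lemma \ref{error}, the $C^{0,1/2}$ norm of $\mathcal B\zeta+\mathcal N_\beta(\nu)$ on the disc is also at most $C\beta\rho^{1/2}$. The interior Schauder estimate for such systems (\cite{GM}, Chapter 5) gives $|\zeta|+|d\zeta|\le C\beta\rho^{1/2}$, which implies (\ref{close}). Smoothness follows by bootstrapping. \qed

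\section{Appendix: Proof of Theorem \ref{main}}
Let $q$ be large and odd, so that $p=3q+1$ is even. Let $\beta=1/q$, let $u$ be the solution of Theorem \ref{existence}, and define $F$ by (\ref{F}). As $q\to\infty$, we have $u\to X$ in $C^1$ on compact subsets of the cylinder, and $u-X\to0$ uniformly on $\{\rho\ge\beta^{3/2}\}$. By (\ref{close}) and Lemma \ref{error}(1),
\begin{equation}\label{ends}
|u-\gamma|+|d(u-\gamma)|\le C\big(\rho^{9/10}+\beta\rho^{1/2}\big)\qquad\text{for }|s|\ge2 .
\end{equation}

\textbf{Step 1: the ends close up.} Since $|\tau_\pm|\le C\beta$, there is an increasing diffeomorphism $s\mapsto\vartheta$ from $\R$ onto $(0,\pi/2)$ with $\vartheta=\Theta(\beta s+\tau_\pm)$ for $\pm s\ge\log q$. It identifies the domain of $F$ with $\Sp^3$ minus the two circles $\vartheta=0$ and $\vartheta=\pi/2$. We regard $w=e^{s+i(q\varphi_1-p\varphi_2)}$ as a map $\Sp^3\to\Sigma$ which sends these circles to $0$ and $\infty$. Consider the solid tori
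\[
N_-=\{|w|\le\beta^{5/4}\},\qquad N_+=\{|w|\ge\beta^{-5/4}\}.
\]
On $N_-$ we have $g_\varphi\gamma=\iota$, and on $N_+$ we have $g_\varphi\gamma=\varepsilon\iota$.

The round metric is $d\vartheta^2+\sin^2\vartheta\,d\varphi_1^2+\cos^2\vartheta\,d\varphi_2^2$. In this metric, (\ref{theta}), (\ref{ends}) and $p,q\le4/\beta$ give on $N_-$
\[
|F-\iota|+|d(F-\iota)|\le C\beta^{-1}\rho^{-\beta}\big(\rho^{9/10}+\beta\rho^{1/2}\big)\le C\beta^{1/8}.
\]
The same bound holds for $F-\varepsilon\iota$ on $N_+$. The middle expression tends to zero with $\rho$. Hence $F$ extends to a $C^1$ map $\Sp^3\to\Sp^7$, and the extension satisfies (\ref{SL}) by Proposition \ref{lift}.

The solid tori $N_\pm$ are tubes about great circles whose radii tend to $\pi/4$. Their intrinsic distances are therefore uniformly comparable to the chordal distance. Since $\iota$ and $\varepsilon\iota$ are restrictions of linear isometries, $F$ is an embedding on each of $N_-$ and $N_+$ for large $q$.

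\medskip
\textbf{Step 2: the transition regions.} We claim that there is $r\in(0,e^{-2})$, independent of $q$, such that for large $q$ the map $F$ is an embedding on $\{|w|\le r\}$ and on $\{|w|\ge1/r\}$. We treat the first set. The second is handled in the same way with the coordinate $1/w$.

The map $B(a,\tau,w)=Q(\Phi_\tau X_a(w))$ is smooth, and it vanishes at $w=0$ by Lemma \ref{invariants}(2). So $\partial_\tau B=O(|w|)$ for bounded $\tau$. On the annulus $\beta^{3/2}\le|w|\le r$ we have $Q\circ v=B(a,\tau,w)$ with $\tau=\beta\log|w|+\tau_-=O(\beta\log q)$. In this step we measure derivatives in the metric $|dw|^2$. Then
\[
|d(Q\circ v)-d(Q\circ X)|\le C\beta\log q,\qquad |Q\circ v-Q\circ X|\le C|w|\,\beta\log q .
\]
By (\ref{close}), on the same annulus,
\[
|d(Q\circ u-Q\circ v)|+|w|^{-1}|Q\circ u-Q\circ v|\le C\beta|w|^{-1/2}\le C\beta^{1/4}.
\]
Let $B_0$ be the differential of $Q\circ X$ at $0$, which is invertible. Given $\delta>0$, for $r$ small and then $q$ large we obtain
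\[
|d(Q\circ u)-B_0|\le\delta,\qquad |Q(u(w))-B_0w|\le\delta|w| .
\]
Any two points $w,w'$ of the annulus are joined in it by a path of length at most $\frac\pi2|w-w'|$. So for small $\delta$ the map $Q\circ u$ embeds the annulus, and $|Q(u(w))|\ge|w|/C$ there. On the other hand, (\ref{ends}) gives
\begin{equation}\label{small}
|Q\circ F|\le C\beta^{27/20}=o(\beta^{5/4})\qquad\text{on }\{|w|\le\beta^{3/2}\}.
\end{equation}

Since $Q\circ F=Q\circ u\circ w$, over the annulus the kernel of $dF$ lies in the kernel of $dw$. The latter is spanned by $a\partial_{\varphi_1}+\partial_{\varphi_2}$, on which $dF\neq0$ by (\ref{dF}). With Step 1, this shows that $F$ is an immersion on $\{|w|\le r\}$.

Suppose that two points of $\{|w|\le r\}$ have the same image. If both lie in $N_-$, they coincide by Step 1. Otherwise one of them has $|w|>\beta^{5/4}$, and by (\ref{small}) both lie over the annulus. Then they have the same $w$, and $g_\varphi u(w)=g_{\varphi'}u(w)$. Since $\T$ acts freely near $X(\Sigma)$, the two points coincide. This proves the claim.

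On $\{r\le|w|\le1/r\}$ the map $P\circ u$ is an immersion for large $q$, by Lemma \ref{invariants}(1). The argument above, with $P$ in place of $Q$, now shows that $F$ is an immersion on all of $\Sp^3$.

\medskip
\textbf{Step 3: injectivity.} Suppose that for a sequence of odd $q\to\infty$ there are two distinct points with the same image. Let $w_q,w_q'$ be their projections to $\Sigma$. Passing to a subsequence, we may assume that $w_q\to w_*$, that $w_q'\to w_*'$, and that the common image converges to a point $z$. By (\ref{ends}), the orbit $\T z$ contains
\begin{itemize}
\item the point $X(w_*)$, if $w_*\ne0,\infty$;
\item a point of the arc $\ell([0,\pi/4])$, if $w_*=0$;
\item a point of the arc $\varepsilon\ell([\pi/4,\pi/2])$, if $w_*=\infty$.
\end{itemize}
The same holds for $w_*'$. The invariant $z_1z_2+z_3z_4$ equals $\frac12$ on the first arc and $-\frac12$ on the second. The invariant $|z_2|$ equals $\frac12$ on $X(\Sigma)$, and on the arcs it takes this value only at $X(0)$ and $X(\infty)$. By Lemma \ref{invariants}(1), either $w_*=w_*'$, or $w_*$ and $w_*'$ are the two poles.

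The case $w_*=w_*'\in\{0,\infty\}$ is excluded by Step 2. If $w_*=w_*'$ is any other point, then $P\circ u$ is injective on a fixed neighbourhood of it for large $q$. Hence $w_q=w_q'$, and the two points coincide because $\T$ acts freely.

It remains to exclude the case in which $w_*$ is the north pole and $w_*'$ is the south pole. By transversality and $C^1$ convergence, the map
\[
(w,w')\mapsto P(u(w))-P(u(w'))
\]
is injective on a fixed neighbourhood of $(w_*,w_*')$ for large $q$. It vanishes at $(w_q,w_q')$, and by symmetry also at $(\bar w_q,\bar w_q')$. So $w_q$ and $w_q'$ are real, with $w_q>0>w_q'$. The angular coordinates $\varphi,\varphi'$ of the two points therefore satisfy
\begin{equation}\label{parity}
q(\varphi_1-\varphi_1')-p(\varphi_2-\varphi_2')\equiv\pi\pmod{2\pi}.
\end{equation}
By symmetry, $u(w_q)$ and $u(w_q')$ are real vectors. They are close to $(0,\frac12,\frac{\sqrt3}2,0)$ and $(0,\frac12,-\frac{\sqrt3}2,0)$ respectively. Comparing the second and third coordinates in $g_\varphi u(w_q)=g_{\varphi'}u(w_q')$, we find
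\[
\varphi_1-\varphi_1'\equiv0,\qquad \varphi_2-\varphi_2'\equiv\pi\pmod{2\pi}.
\]
This contradicts (\ref{parity}), because $p$ is even.

Hence $F$ is a $C^1$ embedding for all large odd $q$. By Lemma \ref{regular}, $L_q=F(\Sp^3)$ is a real analytic special Legendrian submanifold. It is $C^1$-diffeomorphic, and hence diffeomorphic, to $\Sp^3$. Its invariance under the circle is clear from (\ref{F}).

\medskip
\textbf{Step 4: the volume.} By Proposition \ref{lift},
\[
\Vol(L_q)=2\pi q\int|Au|\,|u_s^D|^2\,ds\,dt .
\]
On $|s|\ge2$ we have $|u_s|\le|\gamma'|+C\rho^{1/2}$ by (\ref{ends}). Also $\int|\gamma'|^2ds\le C\beta$, because $|\gamma'|\le\beta$ and $\gamma$ has bounded length. So the integral converges to $\int|AX|\,|X_s^D|^2\,ds\,dt$, with $a=3$. This is the volume of $\Sigma\times[0,1]$ in the metric (\ref{metric}), which equals $3\sqrt3\,\pi$. Thus $\Vol(L_q)/q\to6\sqrt3\,\pi^2$, and Theorem \ref{main} is proved. \qed

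\end{document}
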